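# The optimal Liouville theorem and universal blow-up rates for the fast diffusion and porous medium equations with source

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m>0$ and every Sobolev subcritical $p>\max\{1,m\}$, we prove that $u_t=\Delta u^m+u^p$ has no nontrivial nonnegative solution on $\mathbb R^N\times\mathbb R$. No symmetry, boundedness or decay is assumed, and the Sobolev exponent is sharp. It follows that blow-up is always of type I and that global solutions decay at least at the self-similar rate, with constants independent of the solution. We also treat the Dirichlet problem and the source $|x|^\sigma u^p$.

## 1. Introduction

Consider
$$u_t=\Delta u^m+|x|^\sigma u^p,\qquad m>0,\quad p>\max\{1,m\}.\tag{1}$$
A *solution* in an open subset of $\mathbb R^N\times\mathbb R$ is a continuous function $u\ge0$ satisfying (1) in distributions. A *Dirichlet solution* in $\Omega\times I$ is a solution that is continuous on $\overline\Omega\times I$ and vanishes on $\partial\Omega\times I$. Put
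$$L=\sigma(m-1)+2(p-1),\qquad \alpha=\frac{\sigma+2}{L},\qquad \beta=\frac{p-m}{L},\qquad p_s(\sigma)=\frac{m(N+2+2\sigma)}{N-2},$$
with $p_s(\sigma)=\infty$ if $N\le2$.

For $(N-2)_+/N\le m<1$, Iagar and Sánchez [IS] study radial self-similar solutions of (1), which decay like $t^{-\alpha}$ or blow up like $(T-t)^{-\alpha}$. Such solutions are meant to be prototypes for general ones. We prove that their rates bound all solutions. The main step is a Liouville theorem for solutions defined for all times.

### Previous results

*Linear diffusion, $m=1$.* Quittner [Q] proved the Liouville theorem for $\sigma=0$ and all $p<p_s(0)$. By Poláčik, Quittner and Souplet [PQS], it implies universal estimates. His proof uses the Giga–Kohn monotonicity formula, which has no known nonradial analogue for $m\neq1$. Weights were studied by Phan [Ph]. Guo, Wang and Yuan [GWY] recently reached all $p<p_s(\sigma)$ for $\sigma\ge0$. Guo, Ouyang and Xie [GOX] treated the fully fractional heat equation without a monotonicity formula.

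*Slow diffusion, $m>1$.* For $\sigma=0$, Souplet [So] proved the Liouville theorem up to $p_s(0)$ for bounded radial solutions. Without symmetry, Ammar and Souplet [AS] obtained it, together with universal bounds, below an exponent that is smaller than $p_s(0)$ when $N\ge2$. See [AT, Te] for doubly degenerate equations in restricted ranges, and [FIS] for the range $1<p<m$.

*Fast diffusion, $m<1$.* To my knowledge, no nonradial Liouville theorem or universal blow-up rate was known in the full subcritical range.

### New results

**Theorem A.** *Let $\sigma=0$, $N\geq 1$, $m>0$ and $\max\{1,m\}<p<p_s(0)$. The only solution of (1) in $\mathbb R^N\times\mathbb R$ is $u\equiv0$. The same holds for Dirichlet solutions in $\mathbb R^N_+\times\mathbb R$.*

For an open set $\Omega\subset\mathbb R^N$ and $0<T\le\infty$, write $d=\operatorname{dist}(x,\partial\Omega)$ and $\theta=\min\{t,T-t\}$. Terms containing $d$ are omitted if $\Omega=\mathbb R^N$.

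**Theorem B.** *Under the same assumptions:*

*(i) Every solution in $\Omega\times(0,T)$ satisfies*
$$u(x,t)\le C(N,m,p)\left(\theta^{-\frac1{p-1}}+d^{-\frac2{p-m}}\right).$$

*(ii) If $\Omega$ is a bounded $C^2$ domain, every Dirichlet solution in $\Omega\times(0,T)$ satisfies*
$$u(x,t)\le C(\Omega,m,p)\left(1+\theta^{-\frac1{p-1}}\right).$$

Thus blow-up is always of type I, that is, $\|u(t)\|_\infty\le C(T-t)^{-1/(p-1)}$ near the blow-up time. This holds for the Cauchy problem and for the Dirichlet problem, including nonconvex domains. Every global solution in $\mathbb R^N$ satisfies $\|u(t)\|_\infty\le Ct^{-1/(p-1)}$.

**Theorem C.** *Let $m>0$, $p>\max\{1,m\}$, $\sigma>-\min\{2,N/2\}$, $L>0$, and*
$$p<\min\{p_s(0),p_s(\sigma)\}.\tag{2}$$
*Then the only solution of (1) in $\mathbb R^N\times\mathbb R$ is $u\equiv0$. Every solution in $\Omega\times(0,T)$ satisfies*
$$u(x,t)\le C\,\theta^{-\alpha}\bigl(1+|x|\theta^{-\beta}\bigr)^{-\frac{\sigma}{p-1}}+C\bigl[d^2(|x|+d)^\sigma\bigr]^{-\frac1{p-m}},\tag{3}$$
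*where $C=C(N,m,p,\sigma)$. For radial solutions, (2) can be replaced by $p<p_s(\sigma)$.*

**Sharpness and scope.** For $p\ge p_s(\sigma)$ there are positive bounded radial steady states (see [PS]). So the upper bound on $p$ is optimal in the whole-space part of Theorem A and in Theorem B(i). It is optimal in Theorem C for $\sigma\le0$, and for radial solutions. The rate $\theta^{-\alpha}$ is attained by the self-similar solutions of [IS]. The condition $L>0$ is also assumed in [IS], and is automatic unless $m<1$ and $\sigma>0$.

We do not treat the weights $-\min\{2,N\}<\sigma\le-N/2$, which occur only for $N\le3$. Nor do we treat nonradial solutions when $p_s(0)\le p<p_s(\sigma)$.

### Method

Since there are no steady states, a solution must dissipate a definite amount of energy near every point where it is large. A covering argument then bounds its superlevel sets by the dissipation, and a local energy inequality closes the estimate. The first idea goes back to Quittner [Q], and this scheme is used in [GOX] for the fractional heat operator.

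Nonlinear diffusion obstructs the energy inequality. With $v=u^m$, a cutoff $\phi$ produces the error $\iint v^{1-1/m}|\nabla v|^2|\nabla\phi|^2$. For fast diffusion this is singular at $v=0$, and for $m<1/3$ it has negative degree in $v$. The main new tool is Proposition 7, an energy inequality *modulo bounded functions*. It holds for all $m>0$ and for merely continuous solutions, and the bounded correction is negligible where $v$ is large.

## 2. Preliminaries

Until Section 7 we assume the hypotheses of Theorem C, including (2). For $\sigma=0$ they are those of Theorem A. Put
$$v=u^m,\qquad q=1/m,\qquad r=p/m>\max\{1,q\},\qquad a(x)=|x|^\sigma.$$
Then (1) becomes
$$(v^q)_t=\Delta v+av^r,\tag{4}$$
and we also call $v$ a solution. Note that $a\in L^2_{\rm loc}\cap L^\ell_{\rm loc}$ for some $\ell>\max\{1,N/2\}$.

Dirichlet solutions are extended by zero. An *entire solution* is a solution in $\mathbb R^N\times\mathbb R$ or, if $\sigma=0$, a Dirichlet solution in $\mathbb R^N_+\times\mathbb R$. From Section 3 on, constants $c,C>0$ never depend on the solution.

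We use the theory of uniformly parabolic equations [LSU, Tr] and the following known result.

**Elliptic Liouville theorem** ([GS1, GS2, BG]; see also [PS] and [QS, §8]). *Let $r>1$ and $\sigma>-\min\{2,N\}$. A bounded continuous distributional solution $V\ge0$ of $-\Delta V=|y|^\sigma V^r$ in $\mathbb R^N$ is zero if $(N-2)r<N+2+2\min\{\sigma,0\}$. For radial $V$ it suffices that $(N-2)r<N+2+2\sigma$. If $\sigma=0$ and $(N-2)r<N+2$, the same holds in a half-space with zero boundary values.*

For $N\le2$, the whole-space statement holds because bounded superharmonic functions are constant.

**A barrier.** Fix $\sigma'$ with $-\min\{2,N\}<\sigma'<\min\{\sigma,0\}$. On a given ball choose $b(x)=C_1-C_2|x|^{2+\sigma'}$ so that
$$b\ge1,\qquad -\Delta b\ge1+a+|x|^{\sigma'}.$$
The second inequality holds in distributions, and pointwise for $x\ne0$. Since $2+\sigma'<2$, no $C^2$ function touches $b$ from below at $0$. Hence $b$ may be used as an upper barrier in the classical maximum principle.

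The next lemma goes back to DiBenedetto [D] and Sacks [Sa]. We need it for all $m$ and for unbounded sources, so we recall the reduction to uniformly parabolic theory.

**Lemma 1.** *Let $\ell>\max\{1,N/2\}$. The smooth positive solutions of $(v^q)_t=\Delta v+F$ in a fixed cylinder, with $v\le M$ and $\sup_t\|F(\cdot,t)\|_{L^\ell}\le M$, are equicontinuous on compact subsets.*

*Proof.* Let $P_h=B_h(x_0)\times(t_0-h^2,t_0]$ and $\varepsilon>0$. It suffices to find $\eta>0$ such that, for all sufficiently small $h$,
$$\omega:=\operatorname{osc}_{P_{2h}}v\ge\varepsilon\quad\Longrightarrow\quad\operatorname{osc}_{P_{\eta h}}v\le\omega-\eta.$$
Rescale $P_{2h}$ to $P_2$. This multiplies the norm of $F$ by the small factor $h^{2-N/\ell}$. Put $k_0=\inf_{P_2} v+\omega/2$.

For $\varepsilon/4\le k\le M$ and $0\le v\le k$, the integral $\int_v^kqs^{q-1}(k-s)\,ds$ is comparable to $(k-v)^2$. Testing with $(k-v)_+$ times a squared cutoff therefore gives, at these levels, the Caccioppoli inequalities of a uniformly parabolic equation. De Giorgi's iteration gives $\nu_0>0$ such that $|\{v<k_0\}\cap P_1|\le\nu_0$ implies $v\ge k_0-\omega/4$ in $P_{1/2}$.

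Otherwise, put $\bar u=\max\{v,k_0\}^q$ and $g=\sup_{P_2}\bar u-\bar u\geq 0$. Then
$$g_t\ge\operatorname{div}(m\bar u^{m-1}\nabla g)-|F|,$$
and the coefficient is bounded above and below in terms of $\varepsilon$ and $M$. Also $g\ge c(\varepsilon,M)$ on a subset of $P_1$ of measure at least $\nu_0$. For small $h$, the weak Harnack inequality gives a uniform positive lower bound for $g$ on a fixed smaller cylinder $P_\eta$.

In both cases the oscillation drops by a fixed amount. ∎

**Lemma 2.** *Let $v$ solve (4) near a compact cylinder $\overline U\times\overline I$. Near this cylinder there are smooth functions $v_n>0$, $f_n\ge0$ and $a_n=a_n(x)\in[0,a]$ such that*
$$(v_n^q)_t=\Delta v_n+a_nf_n,\qquad v_n\to v\ \text{ and }\ f_n\to v^r\ \text{ uniformly on }\overline U\times\overline I.$$

*Proof.* Work in a slightly larger smooth cylinder $U'\times(t_0,t_1)$. Let $f_n$ be mollifications of $v^r$. Take $a_n=a$ for $|x|\ge1/n$, and $a_n\equiv1$ if $\sigma=0$. Prescribe smooth positive data converging uniformly to $v$ on the parabolic boundary. The maximum principle bounds $v_n$ below by the minimum of its data, and above by a fixed multiple of $b$. So a classical solution $v_n$ exists.

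Put $Z_n(x,t)=\int_{t_0}^t(v_n-v)\,ds$. Integrating both equations in time gives, for each $t$ and in distributions,
$$\Delta Z_n=v_n^q-v^q+g_n,\qquad |g_n|\le\varepsilon_n|x|^{\sigma'},$$
with $0<\varepsilon_n\to0$. We may also assume $|Z_n|\le\varepsilon_n$ on the parabolic boundary.

Suppose $Z_n-\varepsilon_n(b+t-t_0)$ has a positive maximum. It is attained off the parabolic boundary, and there $v_n-v=\partial_tZ_n\ge\varepsilon_n$. Hence $\Delta(Z_n-\varepsilon_nb)\ge v_n^q-v^q>0$ near that point, which is impossible at a spatial maximum.

The same argument applies to $-Z_n$, so $Z_n\to0$ uniformly. Thus $v_n\to v$ in distributions, and locally uniformly by Lemma 1. ∎

Consequently Lemma 1 applies to bounded families of solutions of (4) and to their rescalings. When $\sigma=0$, interior estimates for $v_n$ also show that $v$ is a classical solution on $\{v>0\}$.

## 3. Intrinsic cylinders and peaks

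For $x\in\mathbb R^N$ and a height $A>0$, define a length $\rho$, a time $\tau$ and an energy $E$ by
$$\rho^2\max\{|x|,\rho\}^\sigma A^{r-1}=1,\qquad \tau=A^{q-1}\rho^2,\qquad E=A^2\rho^{N-2}.\tag{5}$$
Thus $\rho=A^{-(r-1)/(2+\sigma)}$ if this number is at least $|x|$. Otherwise $\rho=|x|^{-\sigma/2}A^{-(r-1)/2}<|x|$. For $\sigma=0$ the three quantities are simply powers of $A$.

**Lemma 3.** *There is $\gamma\in(0,1]$ with the following properties.*

*(a) If $A$ is multiplied by $\lambda\ge1$, then $\rho$ and $\tau$ are multiplied by at most $\lambda^{-\gamma}$, and $E$ by at least $\lambda^\gamma$.*

*(b) If $|y-x|\le K\rho(x,A)$ and $A/2\le A'\le2A$, the values of $\rho,\tau,E$ at $(y,A')$ are comparable to those at $(x,A)$, with constants depending on $K$.*

*(c) The function $\rho(\cdot,A)$ is Lipschitz with constant $|\sigma|/2$.*

*Proof.* As functions of $\log A$, the logarithms of $\rho,\tau,E$ are continuous and piecewise linear. Their slopes are, respectively,
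$$-\frac{r-1}{2+\varsigma},\qquad -\frac{\varsigma(m-1)+2(p-1)}{m(2+\varsigma)},\qquad \frac{N+2+2\varsigma-(N-2)r}{2+\varsigma},\qquad \varsigma\in\{0,\sigma\}.$$
The first two are negative, and the third is positive by (2). This proves (a), and (b) when $y=x$.

Next let $\rho=\rho(x,A)$ and $|y-x|\le K\rho$. Then $\max\{|y|,\rho\}$ and $\max\{|x|,\rho\}$ differ by a factor at most $K+1$. The function $s\mapsto s^2\max\{|y|,s\}^\sigma$ has logarithmic slope at least $\min\{2,2+\sigma\}>0$, so (b) follows.

Finally, $|\nabla_x\rho|=|\sigma|\rho/(2|x|)$ where $\rho<|x|$, and $\rho$ is constant in $x$ elsewhere. This proves (c). ∎

For $z=(x,t)$ with $v(z)>0$, let $\rho(z),\tau(z),E(z)$ be the values at $(x,v(z))$, and put
$$Q_K(z)=\overline B_{K\rho(z)}(x)\times[t-K\tau(z),\,t+K\tau(z)].$$
Call $z$ a *$K$-peak* if $v\le2v(z)$ on $Q_K(z)$. The next lemma is a version of the doubling argument of [PQS].

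**Lemma 4.** *For each $K\ge1$ there is $K'\ge K$ with the following property. If $v(z)>0$ and $v\ge0$ is continuous on $Q_{K'}(z)$, there is a $K$-peak $z'$ with*
$$v(z')\ge v(z),\qquad Q_K(z')\subset Q_{K'}(z),\qquad E(z')\ge c_KE(z).$$

*Proof.* Put $z_0=z$ and $A=v(z)$. As long as $z_i=(x_i,t_i)$ is not a $K$-peak, choose $z_{i+1}\in Q_K(z_i)$ with $v(z_{i+1})>2v(z_i)$. With $\varrho_i=\rho(x_i,A)$, Lemma 3(a) and (c) give
$$\rho(z_i)\le2^{-\gamma i}\varrho_i,\qquad \tau(z_i)\le2^{-\gamma i}A^{q-1}\varrho_i^2,\qquad \varrho_{i+1}\le(1+|\sigma|K2^{-\gamma i})\varrho_i.$$
Hence $\varrho_i\le C_K\varrho_0$, and so $\sum\rho(z_i)\le C_K\rho(z)$ and $\sum\tau(z_i)\le C_K\tau(z)$. Thus all the $Q_K(z_i)$ lie in $Q_{K'}(z)$ for a suitable $K'$. Since $v$ is bounded there, the process stops. The bound on $E(z')$ follows from Lemma 3(a) and (b). ∎

**Lemma 5.** *Let $z_n=(x_n,t_n)$ be a $K_n$-peak of $v_n$, with $K_n\to\infty$. Assume one of the following.*

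1. *Each $v_n$ solves (4) near $Q_{K_n}(z_n)$.*
2. *$\sigma=0$, and $v_n$ is a Dirichlet solution in $\Omega\times I_n$ with $Q_{K_n}(z_n)\subset\mathbb R^N\times I_n$. Here either $\Omega$ is a half-space, or $\Omega$ is a bounded $C^2$ domain and $\rho(z_n)\to0$.*

*Then a subsequence of*
$$V_n(y,s)=v_n(z_n)^{-1}\,v_n\bigl(x_n+\rho(z_n)y,\ t_n+\tau(z_n)s\bigr)$$
*converges locally uniformly to a function $V$ with $0\le V\le2$ and $V(0,0)=1$. After a rigid motion and a parabolic dilation, $V$ is an entire solution of (4) with weight $|y|^\sigma$ or with weight $1$.*

*Proof.* By (5), $V_n$ solves (4) with the weight
$$\left(\frac{|y+\xi_n|}{\max\{|\xi_n|,1\}}\right)^\sigma,\qquad \xi_n=\frac{x_n}{\rho(z_n)}.$$
These weights are bounded in $L^\ell_{\rm loc}$. Along a subsequence they converge in $L^1_{\rm loc}$: to $1$ if $|\xi_n|\to\infty$, and to a positive multiple of $|y+\xi|^\sigma$ if $\xi_n\to\xi$. A parabolic dilation removes the multiple. Lemmas 1 and 2 now settle case 1.

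In case 2 the rescaled domains $\Omega_n$ converge, along a subsequence, to $\mathbb R^N$ or to a half-space. It remains to prove equicontinuity at the boundary.

For large $n$, each point of $\partial\Omega_n$ has an exterior tangent ball $B_1(y_1)$. Let $(y_1,s_0)$ range over a bounded set. In $(\Omega_n\cap B_2(y_1))\times(s_0-1,s_0]$, compare $V_n$ with
$$\overline V=\varepsilon+2(s_0-s)+M\bigl(1-|y-y_1|^{-N}\bigr),\qquad M\ge4.$$
We have $\overline V>V_n$ on the parabolic boundary, and $\Delta\overline V\le-cM$. At a first contact point we would have $\varepsilon\le V_n\le2$ and
$$-2qV_n^{q-1}\le (V_n^q)_s\le-cM+2^r.$$
This is impossible if $M=M(\varepsilon)$ is large. So $V_n\le\varepsilon+C_\varepsilon\operatorname{dist}(y,\partial\Omega_n)$ on each compact set for large $n$, as required. ∎

The next lemma says that every peak dissipates energy, and that this survives small uniform perturbations of $v$.

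**Lemma 6.** *There are $K\ge1$ and $\delta,c\in(0,1)$ with the following property. Let $z$ be a $K$-peak of an entire solution $v$, and put $A=v(z)$. Let $w$ be measurable and $C^1$ in $t$, with $|w-v|\le\delta A/4$ on $Q_K(z)$. Then*
$$\iint_{Q_K(z)\cap\{v\ge\delta A\}}v^{q-1}w_t^2\ge cE(z).$$

*Proof.* We claim that, for suitable $K$ and $\delta$, every such $Q_K(z)$ contains a cylinder $B\times[t_1,t_2]$, with $B$ a ball of radius $\delta\rho(z)$, such that
$$v\ge\delta A\ \text{ on }B\times[t_1,t_2],\qquad |v(\cdot,t_2)-v(\cdot,t_1)|\ge\delta A\ \text{ on }B.\tag{6}$$

If not, take a counterexample for each pair $(K,\delta)=(n,1/n)$, and let $V$ be the limit from Lemma 5. By the elliptic Liouville theorem, $V$ is not independent of time. So there are $y_0$ and $s_1<s_2$ with $V(y_0,s_1)\ne V(y_0,s_2)$. After shrinking the interval, we may also assume $V(y_0,\cdot)>0$ on $[s_1,s_2]$. By continuity and uniform convergence, (6) then holds for the $n$-th solution when $n$ is large. This contradiction proves the claim.

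For $x\in B$ we have $|w(x,t_2)-w(x,t_1)|\ge\delta A/2$. Therefore
$$\int_{t_1}^{t_2}w_t^2\,dt\ge\frac{(\delta A/2)^2}{2K\tau(z)}.$$
Integrate over $B$, and use $\delta A\le v\le2A$ and $A^{q+1}\rho^N/\tau=E$. ∎

## 4. An energy inequality modulo bounded functions

Let $v$ be an entire solution. Put $D_R=B_R\times(-R,R)$ and $\kappa=(1-q)_+$, and define
$$G(x,s)=a^2s^{2r-1-q}+a\,s^{r+1+\kappa}+s^{q+1+\kappa}+s^{2+\kappa},\qquad I(R)=\iint_{D_R}G\bigl(x,\max\{v,1\}\bigr).$$
All powers of $s$ in $G$ are positive. Also $I(R)<\infty$, because $a\in L^2_{\rm loc}$.

**Proposition 7.** *Let $1\le R<R+h\le2$. There is a measurable function $w$, of class $C^1$ in $t$, such that*
$$|w-v|\le Ch^{-2}\ \text{ in }D_R,\qquad \iint_{D_R\cap\{v\ge1\}}v^{q-1}w_t^2\le Ch^{-4}I(R+h).$$

*Proof.* **Step 1: smoothing.** In the whole-space case let $U=B_3$. In the half-space case choose a smooth domain $U\Subset\mathbb R^N_+\cap B_3$ with $v<1/2$ on $(\overline B_2\setminus U)\times[-2,2]$. Put $Q=U\times(-2,2)$, and let $b$ be the barrier for $B_3$.

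Lemma 2 gives smooth functions $\tilde v>0$, $f\ge0$ and $\tilde a(x)\in[0,a]$ such that, on $\overline Q$,
$$|\tilde v-v|\le\tfrac12,\qquad |f-\tilde v^r|\le1,\qquad \mathcal P\tilde v=\tilde af,\qquad\text{where }\ \mathcal P=q\tilde v^{q-1}\partial_t-\Delta.$$
We regard $\mathcal P$ as a linear operator. Note that $\tilde v<1$ on $(\partial U\cap B_2)\times[-2,2]$.

Choose $\phi\in C_c^\infty(D_{R+h})$ with $0\le\phi\le1$, with $\phi=1$ on $D_R$, and with derivatives of order $j\le3$ bounded by $Ch^{-j}$. Then
$$\mathcal P(\phi\tilde v)=\tilde a\phi f+J,\qquad J=q\tilde v^q\phi_t-2\nabla\phi\cdot\nabla\tilde v-\tilde v\Delta\phi.$$

**Step 2: the bounded correction.** Let $\chi:\mathbb R\to[0,1]$ be smooth, with $\chi(s)=0$ for $s\le1$ and $\chi(s)=1$ for $s\ge2$. Let $w$ solve
$$\mathcal Pw=\tilde a\phi\tilde v^r+\chi(\tilde v)J\ \text{ in }Q,\qquad w=0\ \text{ on the parabolic boundary}.\tag{7}$$
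The right side is smooth and vanishes near $t=-2$, so $w\in C^\infty(\overline Q)$. Extend $w$ by zero for $x\notin U$.

The function $H=\phi\tilde v-w$ satisfies $|H|\le1$ on the parabolic boundary. Since $1-\chi(\tilde v)$ vanishes where $\tilde v\ge2$,
$$|\mathcal PH|\le a+(1-\chi(\tilde v))|J|\le a+Ch^{-2}\bigl(1+e^{-\tilde v}|\nabla\tilde v|^2\bigr).$$
On the other hand, $\mathcal P\tilde v\ge0$ gives
$$\mathcal P\bigl(b+1-e^{-\tilde v}\bigr)=-\Delta b+e^{-\tilde v}\bigl(\mathcal P\tilde v+|\nabla\tilde v|^2\bigr)\ge1+a+e^{-\tilde v}|\nabla\tilde v|^2.$$
The maximum principle yields $|H|\le Ch^{-2}(b+1-e^{-\tilde v})$. Hence
$$|\phi\tilde v-w|\le M:=Ch^{-2}\quad\text{in }Q.\tag{8}$$
This constant does not depend on any bound for the coefficient $\tilde v^{q-1}$. The first assertion follows.

**Step 3: the source term.** Multiply (7) by $w_t$ and integrate. The zero initial and boundary data give
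$$\iint_Qq\tilde v^{q-1}w_t^2\le\iint_Q\tilde a\phi\tilde v^rw_t+\iint_Q\chi(\tilde v)Jw_t.\tag{9}$$
Put $W=(w-M-1)_+$. By (8),
$$\phi\tilde v-2M-1\le W\le(\phi\tilde v-1)_+.$$
In particular, $\phi$ is bounded away from zero on the support of $W$. Products containing $W$ are understood to be zero where $W=0$. Where $\phi>0$,
$$0\le\phi\tilde v^r-\phi^{1-r}W^r=\phi^{1-r}\bigl((\phi\tilde v)^r-W^r\bigr)\le r(2M+1)\tilde v^{r-1}.$$
Integration by parts in time gives
$$\iint_Q\tilde a\phi^{1-r}W^rw_t=\frac{r-1}{r+1}\iint_Q\tilde a\phi^{-r}\phi_tW^{r+1}\le\iint_Qa|\phi_t|\tilde v^{r+1}.$$
Insert these two estimates in (9) and apply Young's inequality:
$$\iint_Q\tilde v^{q-1}w_t^2\le C\iint_{Q\cap D_{R+h}}\Bigl(h^{-1}a\tilde v^{r+1}+h^{-4}a^2\tilde v^{2r-1-q}+\chi(\tilde v)^2\tilde v^{1-q}J^2\Bigr).$$
Put $\psi=|\nabla\phi|^2$. Then
$$\tilde v^{1-q}J^2\le Ch^{-4}(\tilde v^{q+1}+\tilde v^{3-q})+C\psi\,\tilde v^{1-q}|\nabla\tilde v|^2.$$
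We have $3-q\le2+\kappa$ and $\tilde v\le2\max\{v,1\}$, and $\chi(\tilde v)=0$ where $\tilde v\le1$. Therefore
$$\iint_Q\tilde v^{q-1}w_t^2\le Ch^{-4}I(R+h)+C\iint_Q\psi\,\chi(\tilde v)^2\tilde v^{1-q}|\nabla\tilde v|^2.\tag{10}$$

**Step 4: the gradient term.** Let $\Lambda$ and $\Gamma$ vanish on $[0,1]$ and satisfy $\Lambda''=\chi^2s^{1-q}$ and $\Gamma'=qs^{q-1}\Lambda'$. Then
$$0\le\Lambda'\le s^{1+\kappa},\qquad 0\le\Lambda\le s^{2+\kappa},\qquad 0\le\Gamma\le s^{q+1+\kappa},$$
and
$$\Gamma(\tilde v)_t-\Delta\Lambda(\tilde v)+\Lambda''(\tilde v)|\nabla\tilde v|^2=\tilde af\Lambda'(\tilde v).$$
Multiply by $\psi$ and integrate. There are no boundary terms, because $\tilde v<1$ where the support of $\psi$ meets the lateral boundary. Since $f\le2\tilde v^r$ where $\tilde v\ge1$,
$$\iint_Q\psi\Lambda''(\tilde v)|\nabla\tilde v|^2=\iint_Q\bigl(\psi\tilde af\Lambda'(\tilde v)+\psi_t\Gamma(\tilde v)+\Lambda(\tilde v)\Delta\psi\bigr)\le Ch^{-4}I(R+h).$$
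This bounds the last term of (10). Finally, $D_R\cap\{v\ge1\}\subset Q$, and $v$ and $\tilde v$ are comparable on this set. ∎

## 5. Proof of the Liouville theorems

Let $v$ be an entire solution. Fix $K$ and $\delta$ from Lemma 6, and the corresponding $K'$ from Lemma 4.

**Step 1: $G$ is of lower order.** We claim that for $|x|\le2$, $A\ge1$ and any fixed $k\ge1$,
$$\tau\int_{B_{k\rho}(x)}G(y,2A)\,dy\le C_kA^{-\gamma}E,\tag{11}$$
where $\rho,\tau,E$ are evaluated at $(x,A)$.

Put $\bar a=\max\{|x|,\rho\}^\sigma=A^{1-r}\rho^{-2}$. Since $2\sigma>-N$, the means of $a$ and $a^2$ over $B_{k\rho}(x)$ are at most $C_k\bar a$ and $C_k\bar a^2$. Divide the four quantities
$$\bar a^2A^{2r-1-q},\qquad \bar aA^{r+1+\kappa},\qquad A^{q+1+\kappa},\qquad A^{2+\kappa}$$
by $E/(\rho^N\tau)=A^{3-q}\rho^{-4}$. The quotients are
$$A^{-2},\qquad A^\kappa\tau,\qquad A^\kappa\tau\cdot\tau,\qquad A^\kappa\tau\cdot\rho^2.$$
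Now $A^\kappa\tau$ equals $\tau$ if $q\ge1$, and equals $\rho^2$ if $q<1$. Lemma 3(a) gives $\rho,\tau\le CA^{-\gamma}$. This proves (11).

**Step 2: high points carry dissipation.** Let $1\le R<R+2h\le2$. Take $w$ from Proposition 7, with $R+h$ in place of $R$. Let $\nu$ be the measure with density $v^{q-1}w_t^2$ on $D_{R+h}\cap\{v\ge1\}$. Its total mass satisfies
$$\|\nu\|\le Ch^{-4}I(R+2h).$$

Put $\lambda=\lambda_0h^{-4/\gamma}$, where $\lambda_0$ is a large constant. Then $\delta\lambda\ge1$, and $|w-v|\le\delta\lambda/4$ on $D_{R+h}$. If $z\in D_R$ and $v(z)\ge\lambda$, then $\rho(z),\tau(z)\le C\lambda_0^{-\gamma}h^4$, so $Q_{K'}(z)\subset D_{R+h}$. Lemmas 4 and 6 now give
$$E(z)\le C\,\nu\bigl(Q_{K'}(z)\bigr)\qquad\text{for all }z\in D_R\text{ with }v(z)\ge\lambda.\tag{12}$$

**Step 3: covering.** For $j\ge0$ let $S_j=D_R\cap\{2^j\lambda\le v<2^{j+1}\lambda\}$. Choose a maximal family of points $z_i\in S_j$ whose cylinders $Q_{K'}(z_i)$ are pairwise disjoint. The family is finite, since the volumes of these cylinders are bounded below.

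For every $z\in S_j$, the cylinder $Q_{K'}(z)$ meets some $Q_{K'}(z_i)$. By Lemma 3(b), applied at a common point, the two cylinders have comparable dimensions. Hence the cylinders $Q_k(z_i)$ cover $S_j$ for a fixed constant $k$. By (11), (12) and disjointness,
$$\iint_{S_j}G(x,v)\le C(2^j\lambda)^{-\gamma}\sum_iE(z_i)\le C(2^j\lambda)^{-\gamma}\|\nu\|.$$

Sum over $j$ and add the contribution of $\{v<\lambda\}$. If $s_0$ is the largest exponent in $G$, we get
$$I(R)\le C\lambda^{s_0}+C\lambda^{-\gamma}h^{-4}I(R+2h)=C\lambda^{s_0}+C\lambda_0^{-\gamma}I(R+2h),$$
with $C$ independent of $\lambda_0$. Fix $\lambda_0$ large. Then
$$I(R)\le\tfrac12I(R')+C(R'-R)^{-4s_0/\gamma}\qquad(1\le R<R'\le2).$$
Since $I(2)<\infty$, the standard iteration lemma [G, Ch. V, Lemma 3.1] absorbs the first term on the right. Thus
$$I(3/2)\le C\quad\text{for every entire solution.}\tag{13}$$

**Step 4: scaling.** Combine (13), Proposition 7 with $R=1$ and $h=1/2$, and Lemma 6. There is a constant $C_*$ such that every $K$-peak $z$ of every entire solution satisfies
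$$Q_K(z)\subset D_1\ \text{ and }\ v(z)\ge C_*\quad\Longrightarrow\quad E(z)\le C_*.\tag{14}$$

Suppose $v\not\equiv0$. By Lemma 4, $v$ has a $K$-peak $z=(x_0,t_0)$. Put $\mu=(2+\sigma)/(r-1)$. For each $n\geq 1$,
$$v_n(x,t)=n^\mu v(nx,n^{1/\beta}t)$$
is an entire solution with a $K$-peak at $(x_0/n,\,t_0/n^{1/\beta})$. The height, length, time and energy of this peak are
$$n^\mu v(z),\qquad n^{-1}\rho(z),\qquad n^{-1/\beta}\tau(z),\qquad n^{2\mu-N+2}E(z).$$
We have $\mu,\beta>0$. Moreover $2\mu>N-2$, because $p<p_s(\sigma)$. For large $n$ this contradicts (14).

This proves Theorem A, and the Liouville assertion of Theorem C under (2). ∎

## 6. Proof of the universal estimates

We claim that there is $K_*$ such that, whenever $v$ is a solution in an open set $\mathcal O$ and $v(z)>0$, the cylinder $Q_{K_*}(z)$ is not contained in $\mathcal O$.

Otherwise, Lemma 4 gives $n$-peaks of solutions for every $n$. Lemma 5 then gives a nonzero entire solution with weight $|y|^\sigma$ or $1$. Section 5 excludes both, since our hypotheses remain valid when $\sigma$ is replaced by $0$. This proves the claim.

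Take $\mathcal O=\Omega\times(0,T)$. At each point $z=(x,t)$ with $u(z)>0$, either $K_*\rho\ge d$ or $K_*\tau\ge\theta$.

In the first case, (5) gives
$$u(z)^{m-p}=\rho^2\max\{|x|,\rho\}^\sigma\ge c\,d^2(|x|+d)^\sigma.$$

For the second case, note that $\max\{|x|,\rho\}=\max\{|x|,\tau^\beta\}$. Indeed, $\rho=\tau^\beta$ when $\rho\ge|x|$, and both quantities decrease with $A$. The function $s\mapsto s\max\{|x|,s^\beta\}^\sigma$ is increasing, because $1+\beta\sigma=\alpha(p-1)>0$. Hence
$$u(z)^{1-p}=\tau\max\{|x|,\tau^\beta\}^\sigma\ge c\,\theta(|x|+\theta^\beta)^\sigma=c\,\theta^{\alpha(p-1)}(1+|x|\theta^{-\beta})^\sigma.$$
This proves (3). The case $\sigma=0$ is Theorem B(i).

Suppose that Theorem B(ii) fails. Then there are Dirichlet solutions $u_n$ and points $z_n$ with
$$u_n(z_n)\ge n\bigl(1+\theta_n^{-1/(p-1)}\bigr).$$
So $v_n(z_n)\to\infty$, and $\tau(z_n)=u_n(z_n)^{1-p}\le n^{1-p}\theta_n$. Apply Lemma 4 to the extensions by zero. We obtain $K_n$-peaks with $K_n\to\infty$, whose cylinders lie within the time intervals of existence. Their heights tend to infinity, so their lengths $\rho$ tend to zero.

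Lemma 5 gives a nonzero entire solution in $\mathbb R^N$ or in a half-space. This contradicts Theorem A. ∎

## 7. Radial solutions

It remains to prove Theorem C for radial solutions when $\sigma>0$ and $p_s(0)\le p<p_s(\sigma)$. For a set $X$, let $\widehat X$ be the union of its images under the orthogonal transformations of space. For fixed $k>0$, the measure of $\widehat{B_{k\rho}(x)}$ is comparable to
$$\omega=\rho\max\{|x|,\rho\}^{N-1}.$$
Redefine $E=A^2\rho^{-2}\omega$. We repeat the proof within the class of radial solutions, with the following changes.

*Lemmas 3 and 4.* Where $\rho\ge|x|$, the energy $E$ is unchanged. Where $\rho<|x|$, it equals $A^2\rho^{-1}|x|^{N-1}$, which has logarithmic slope $2+(r-1)/2>0$ in $A$. So both lemmas hold under $p<p_s(\sigma)$ alone.

*Lemma 5.* The function $V_n$ is radial about $-\xi_n$. If $|\xi_n|\to\infty$, the limit depends on one space coordinate only. It is then a nonzero entire solution with $N=1$ and $\sigma=0$, which Theorem A excludes. Hence the limit is, after translation and dilation, a radial entire solution with weight $|y|^\sigma$.

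*Lemma 6.* Use the radial elliptic Liouville theorem. By symmetry, (6) holds with $\widehat B$ in place of $B$, and $|\widehat B|\ge c\,\omega$. So the lemma holds with $\widehat{Q_K(z)}$ in place of $Q_K(z)$, and with the new $E$.

*Sections 4–6.* Proposition 7 does not use (2). Estimate (11) holds over $\widehat{B_{k\rho}(x)}$, since $a\le C_k\bar a$ there and $E/(\omega\tau)=A^{3-q}\rho^{-4}$. In the covering, choose a maximal family for which the sets $\widehat{Q_{K'}(z_i)}$ are disjoint. The sets $\widehat{Q_k(z_i)}$ then cover $S_j$. The new $E$ scales by the same factor $n^{2\mu-N+2}$, so the Liouville theorem follows as before. Section 6 then gives (3).

This completes the proof of Theorem C. ∎
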